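\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\begin{document}
\title{{\bf Boundedness of spurious poles for functions with logarithmic branch points}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the diagonal Pad\'e approximants of a function with finitely many algebro-logarithmic singularities with rational exponents have a bounded number of spurious poles. The branch points may be in any position and the local monodromy may be infinite, so the theorem covers all irrational $G$-functions. We also determine the error of approximation up to a power of the degree.
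\end{abstract}
\tableofcontents

\section{Introduction}

Let $\alpha$ be a germ of meromorphic function at $\infty$ which continues analytically, in a multivalued way, along all paths in $\C\setminus A$, where $A$ is finite. Its $n$-th diagonal Pad\'e approximant is the fraction $\pi_n=P_n/Q_n$, in lowest terms, such that
\[
\deg Q_n\le n,\qquad R_n:=Q_n\alpha-P_n=O(z^{-n-1})\quad(z\to\infty).
\]
In \cite{s2}, Stahl showed that $\pi_n\to\alpha$ in capacity on a domain $D\ni\infty$ whose complement $S$ is a system of cuts of minimal capacity. Uniform convergence is obstructed by the poles of $\pi_n$ which stay in $D$ and do not correspond to poles of $\alpha$. They are called spurious. Stahl's theorem shows that a compact subset of $D$ contains $o(n)$ of them.

Nuttall conjectured that their number is bounded when $\alpha$ is algebraic (see \cite{s3}), and Stahl treated hyperelliptic functions in \cite{s1}. Aptekarev and Yattselev \cite{a-y} studied the wider class in which logarithms are allowed. They obtained strong asymptotics of $Q_n$ under the following restrictions. Each singularity involves a single power or a single logarithm. Each branch point on $S$ is the end of exactly one arc, and the other vertices are trivalent. Finally, the jump of $\alpha$ across $S$ does not vanish away from the branch points.

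Our aim is to bound the number of spurious poles for arbitrary logarithmic singularities with rational exponents, in arbitrary position.

\begin{definition}\label{class}
We call $\alpha$ {\bf algebro-logarithmic} if it is not rational and every branch of $\alpha$ near every $a\in A$ is a finite sum
\[
\sum_m\phi_m\bigl((z-a)^{1/q}\bigr)\log^m(z-a),
\]
where $q$ is a positive integer and the $\phi_m$ are meromorphic at $0$. $\square$
\end{definition}

Let $g$ be the Green function of $D$ with pole at $\infty$. We count $\infty$ as a zero of $Q_n$ of order $n-\deg Q_n$, and as a zero of $R_n$ of order ${\rm ord}_\infty R_n-n$. Here is the main result.

\begin{theorem}\label{main}
Let $\alpha$ be algebro-logarithmic.
\begin{enumerate}
\item There is an integer $N$, depending only on $\alpha$, such that for every compact $K\subset D$ and all sufficiently large $n$, each of $Q_n$ and $R_n$ has at most $N$ zeros in $K$.
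\item Let $D'$ be a relatively compact subdomain of $D\setminus(A\cup\{\infty\})$ and let $K\subset D'$ be compact. Let $p_i$ be the zeros of $Q_n$ in $D'$ and $r_i$ those of $R_n$. Then, uniformly on $K$,
\[
|\alpha(z)-\pi_n(z)|=n^{O(1)}\,e^{-2ng(z)}\,\frac{\prod_i|z-r_i|}{\prod_i|z-p_i|}.\qquad\square
\]
\end{enumerate}
\end{theorem}

Theorem \ref{main} is less precise than the asymptotics of \cite{a-y}, but it requires no genericity. The essential case is that of a point with infinite local monodromy at which several arcs of $S$ meet, with jumps of different orders of magnitude. The theorem has the following consequence.

\begin{corollary}\label{cor}
Let $\alpha$ be algebro-logarithmic, for instance $\alpha(z)=F(1/z)$ for a $G$-function $F$ which is not rational. Then every subsequence of $\{\pi_n\}$ has a subsequence which converges to $\alpha$ locally uniformly on $D\setminus(A\cup\{\infty\})$ outside at most $N$ points. $\square$
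\end{corollary}

\begin{remark}
Exceptional points cannot be avoided, by Buslaev's counterexample to the Baker--Gammel--Wills conjecture \cite{bu}. Our proof gives no explicit value of $N$. It does not cover irrational exponents or irregular singularities. $\square$
\end{remark}

After the preliminaries in Section 2, the proof has two steps. In Section 3 we put a hermitian metric on the pairs $(P,Q)$ for which the logarithm of the norm is almost subharmonic. It shows that many spurious poles would force $(P_n,Q_n)$ to concentrate at the vertices of $S$. In Section 4 we exclude such concentration by means of a nonlinear Wronskian. Section 5 combines the two steps.

The metric is a soft version of the Szeg\H{o} function of \cite{n-s,a-y} and of the opening of lenses of Deift and Zhou \cite{d-z}. Wronskians are the classical tool for rational approximation to solutions of differential equations \cite{c-c,o}. Ours is attached to a holomorphic motion. Holomorphic motions were applied to value distribution with moving targets by Yamanoi \cite{y}, and tangencies with their leaves were studied in \cite{e-g}.

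The letters $C,c$ denote positive constants which may change from line to line and never depend on $n$. We usually write $P,Q,R$ for $P_n,Q_n,R_n$.

\section{Preliminaries}
This section fixes the notation and records the results which we quote.

\subsection{The compact of minimal capacity}

The next theorem is due to Stahl \cite{s2,s4}. The proof by Perevoznikova and Rakhmanov for a finite set $A$ is presented in \cite[Section 3]{a-y}.

\begin{theorem}\label{stahl}
There is a compact $S\subset\C$, a finite union of analytic arcs, with the following properties.
\begin{enumerate}
\item $D=\hat\C\setminus S$ is connected and $\alpha$ is meromorphic on $D$.
\item $(2\partial g/\partial z)^2$ is a rational function with at most simple poles, and $\partial g/\partial z$ changes sign across each arc.
\item On each arc the continuations $\alpha_+,\alpha_-$ of $\alpha$ from the two sides are distinct. $\square$
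\end{enumerate}
\end{theorem}
The extremal problem which defines $S$ involves only loops in $\C\setminus A$, so other branches of $\alpha$ may be singular at $\infty$. We put $g=0$ on $S$ and $\rho=\alpha_+-\alpha_-$.

\subsection{Coordinates at a vertex}\label{coord}

Let $e\in S$, let $d-2$ be the order of $(\partial g/\partial z)^2$ at $e$, and put $\gamma=\gamma_e=d/2$. There is a holomorphic coordinate $w$ centered at $e$ with $g=|{\rm Im}\,w^{\gamma}|$. We write $w=\exp\zeta$ and $\zeta=x+iy$. Then
\[
g=e^{\gamma x}|\sin\gamma y|,
\]
and $D$ corresponds to the half strips
\[
\Sigma_j=\{y_j<y<y_{j+1}\},\qquad y_j=j\pi/\gamma\quad(j\in\Z).
\]
Let $\alpha_j$ be the continuation of $\alpha|_{\Sigma_j}$ to a left half plane, and put $R^{j}=Q\alpha_j-P$. Then
\[
\alpha_{j+d}(\zeta+2\pi i)=\alpha_j(\zeta),\qquad \rho_j:=\alpha_j-\alpha_{j-1}\not\equiv0 .
\]
By Definition \ref{class} there are $q$ and $m_0$ such that
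\begin{equation}\label{exp}
\alpha_j(\zeta)=\sum_{a\in q^{-1}\Z,\ a\ge a_0}e^{a\zeta}p_{j,a}(\zeta),
\end{equation}
where the $p_{j,a}$ are polynomials of degree at most $m_0$. The remainder after the term of index $a$ is $O(|\zeta|^{m_0}e^{(a+1/q)x})$. In particular, as $x\to-\infty$ in a horizontal strip, $\rho_j$ has no zeros and
\begin{equation}\label{logder}
(\log\rho_j)'=a+m\zeta^{-1}+O(x^{-2}),\qquad(\log\rho_j)''=O(x^{-2})
\end{equation}
for some real $a$ and $m$.

Hence there is a finite set $E\subset S$ which contains $A\cap S$, the points with $d\ne2$, and the zeros of the jumps $\rho$. We call its elements {\bf vertices}. We set
\[
\tau(z)=\prod_{e\in E}|z-e|^{\gamma_e},\qquad\Gamma=\sum_{e\in E}\gamma_e\ge1 .
\]
Near a vertex $\tau$ is comparable to $e^{\gamma x}$.

For the arcs of $S\setminus E$ we fix disjoint bounded neighbourhoods, called lenses, on which $\alpha_\pm$ are holomorphic and $\rho\ne0$. Near a vertex they are the strips $|y-y_j|<\pi/(4\gamma)$. We also fix $\chi_0\in C^\infty(\C\setminus E)$ which is supported in the lenses, equals $1$ near $S\setminus E$, and depends only on $y$ near each vertex.

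\subsection{Holomorphic motions}

We use the theorem of Bers and Royden \cite[Theorems 2 and 3]{b-r} in the following form. A holomorphic motion over the unit disk of a finite set $Y\supset\{0,1,\infty\}$, fixing $0,1,\infty$, extends to a holomorphic motion of $\hat\C$ over the disk of radius $1/3$. The Beltrami coefficient of the extension is holomorphic in the parameter and is a harmonic Beltrami differential on $\hat\C\setminus Y$.

\begin{lemma}\label{motion}
Let $a_0,\dots,a_m$ $(m\ge1)$ be holomorphic functions with disjoint graphs on a disk of radius $6r$. Over the concentric disk of radius $2r$ there is a family of holomorphic functions, called {\bf leaves}, which contains the $a_j$ and has exactly one graph through each point $(\zeta,\xi)$, $\xi\in\C$. Let $v(\zeta,\xi)$ be the derivative of that leaf at $\zeta$. Then $v$ is continuous, and the following hold over the disk of radius $r$ with an absolute constant $C$.
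\begin{enumerate}
\item Off the graphs of the $a_j$, the function $v$ is smooth and
\[
v_{\bar\zeta}+v_{\bar\xi}\,\bar v=0,\qquad|v_{\bar\xi}|\le C/r .
\]
\item For distinct leaves $\lambda_0,\lambda_1,\lambda_2$, the function $F=(\lambda_1-\lambda_0)/(\lambda_2-\lambda_0)$ satisfies
\[
|F'/F|\le Cr^{-1}\bigl(1+\bigl|\log|F|\bigr|\bigr).\qquad\square
\]
\end{enumerate}
\end{lemma}
{\bf Proof of Lemma \ref{motion}}. We normalize $a_0,a_1$ to $0,1$ by a fiberwise affine map, apply the theorem, and undo the normalization. This gives a motion $h(\zeta,s)$, whose leaves are the functions $h(\cdot,s)$. The continuity of $v$ follows from that of $h$ and Cauchy's formula.

Harmonic Beltrami differentials on $\hat\C\setminus Y$ form a finite dimensional space of smooth functions. By elliptic regularity $h$ is smooth, and a local diffeomorphism in $s$, off the marked points. Applying $\partial_{\bar\zeta}$ to $v(\zeta,h)=h_\zeta$ gives the equation in 1. Applying $\partial_s$ and $\partial_{\bar s}$ shows that $\mu=h_{\bar s}/h_s$ satisfies
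\[
|\mu_\zeta|=|v_{\bar\xi}|(1-|\mu|^2).
\]
The Schwarz--Pick lemma now gives the inequality in 1.

Finally, $F$ omits $0,1,\infty$, and the hyperbolic density of $\C\setminus\{0,1\}$ at $\xi$ is at least $c/(|\xi|(1+|\log|\xi||))$. This gives 2. $\square$

\section{A hermitian metric on the pairs $(P,Q)$}

We now show that many zeros in $D$ force $(P,Q)$ to decay quickly as we move away from the vertices. In this section $C$ and $c$ depend only on $\alpha$.

\subsection{An approximate Szeg\H{o} function}

\begin{lemma}\label{szego}
There is a real function $t\in C^\infty(D)$, vanishing near $\infty$, with the following properties.
\begin{enumerate}
\item The function $\theta$ which equals $t+\log|\rho|$ on the $+$ side of an arc of $S\setminus E$, and $-(t+\log|\rho|)$ on the $-$ side, extends smoothly across the arc.
\item Near a vertex, in the coordinate $\zeta$, the function $t$ and its first two derivatives are $O(|x|)$, and $\Delta t=O(x^{-2})$. $\square$
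\end{enumerate}
\end{lemma}
{\bf Proof of Lemma \ref{szego}}. Condition 1 is preserved by partitions of unity on $\hat\C$, and $-\chi_0\log|\rho|$ satisfies it. So it is enough to construct $t$ near a vertex.

Put $l_j(x)=\log|\rho_j(x+iy_j)|$, so that $l_{j+d}=l_j$. By (\ref{logder}),
\[
l_j=O(|x|),\qquad l_j'=O(1),\qquad l_j''=O(x^{-2}).
\]
Since $a$ and $m$ are real, $\log|\rho_j|-l_j$ is $O(x^{-2})$ on the lens around $y=y_j$, together with its first two derivatives.

Let $L=\sum_{j=1}^d(-1)^jl_j$. We set $(b_0,b)=(L,0)$ if $d$ is odd and $(b_0,b)=(0,L/\pi)$ if $d$ is even. We define $b_j(x)$ for $j\in\Z$ by
\[
b_j=b_{j-1}-2(-1)^jl_j .
\]
On $\Sigma_j$ we put
\[
t=(-1)^j\bigl(b_j(x)+y\,b(x)\bigr)-\chi_0\cdot(\log|\rho|-l),
\]
where $(\rho,l)=(\rho_i,l_i)$ on the lens around $y=y_i$. We have $b_{j+d}=-b_j$ for odd $d$, and $b_{j+d}=b_j-2\pi b$ for even $d$. Hence $t$ is $2\pi i$-periodic. The recursion gives 1, and the estimates above give 2. $\square$

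\subsection{Concentration at the vertices}

For a constant $C_0$ to be chosen below, let
\[
\Omega=\{z\in\hat\C\mid n\tau(z)>C_0\log n\}.
\]
For large $n$ its complement consists of small neighbourhoods of the vertices. We normalize $(P,Q)$ by
\begin{equation}\label{norm}
\max_{\partial\Omega}\,(|P|+|Q|)=1 .
\end{equation}

\begin{proposition}\label{conc}
There are constants $C_0,C_1$, depending only on $\alpha$, with the following properties.
\begin{enumerate}
\item On each compact subset of $D\setminus A$ we have $|R|e^{ng},\ |Q|e^{-ng}\le n^{C_1}$ for large $n$.
\item Fix an integer $k\ge1$, a compact $K\subset D$ and a closed disk $B\subset D\setminus(A\cup\{\infty\})$. Let $n$ be sufficiently large, and suppose that
\begin{enumerate}
\item one of $Q,R$ has at least $k$ zeros in $K$, or
\item one of $|R|e^{ng}$, $|Q|e^{-ng}$ is at most $n^{-C_1k}$ on $B$.
\end{enumerate}
Put $\kappa=k/(2\Gamma)$. Then at every vertex, for $-2\log n\le\gamma x\le-\frac12\log n$, we have
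\begin{equation}\label{star}
|R^j|\le n^{C_1}M(x)e^{-ng},\qquad|Q|\le n^{C_1}M(x)e^{ng}\qquad\mbox{on }\bar\Sigma_j,
\end{equation}
where $M(x)=\min\{1,(ne^{\gamma x})^{-\kappa}\}$. $\square$
\end{enumerate}
\end{proposition}
{\bf Proof of Proposition \ref{conc}}. We allow $k=0$, which will give 1. We enlarge $K$ to contain $B$ and $\infty$. Any factor depending only on $K,B,k$ is less than $n$ for large $n$, so it does not affect the constants $C$.

\medskip\noindent{\bf Step 1. The weight.}
Let ${\cal X}$ be the compact Riemann surface of $\partial g/\partial z$. It is made of two copies $D_1,D_2$ of $D$ glued crosswise along the arcs. We regard $R$ as a function on $D_1$ and $Q$ as a function on $D_2$.

In case (a), let $\mu$ be the sum of the point masses at $k$ of the zeros. In case (b), let $\mu$ be $k$ times a fixed smooth probability measure on $B$. In both cases $\mu$ is placed on the sheet of the function concerned. Let $\Psi^0$ be the solution of mean zero, for a fixed area form on ${\cal X}$, of
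\[
\Delta\Psi^0=\pi k(\delta_{\infty_1}+\delta_{\infty_2})-2\pi\mu ,
\]
and put $\Psi=\Psi^0+\kappa\log\tau$. Away from the vertices $\Delta\Psi=-2\pi\mu$. Over a neighbourhood of $S$, the function $\Psi^0$ is bounded independently of $n$. We write $\Psi_1,\Psi_2$ for the restrictions of $\Psi$ to $D_1,D_2$.

\medskip\noindent{\bf Step 2. The metric.}
Let $\chi$ be a cutoff like $\chi_0$ which equals $\chi_0$ near $E$ and vanishes near $K$. On either half of a lens, let $\alpha^*$ be the branch continued from the other half. We set
\[
U=|R|^2e^{2ng+t+2\Psi_1}+\Bigl|Q+\frac{\chi R}{\alpha^*-\alpha}\Bigr|^2e^{-2ng-t+2\Psi_2}.
\]
Where $\chi=1$, the expression inside the second modulus is $(Q\alpha^*-P)/(\alpha^*-\alpha)$. So on both sides of an arc
\begin{equation}\label{arc}
U=|\rho|^{-1}\Bigl(|Q\alpha_+-P|^2e^{2ng_++\theta+2\Psi_+}+|Q\alpha_--P|^2e^{-2ng_+-\theta+2\Psi_-}\Bigr).
\end{equation}
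Here $g_+$ is the harmonic continuation of $g$ from the $+$ side, and $\Psi_\pm$ are those of $\Psi_1$ from the $\pm$ sides. Thus $U$ is smooth across $S\setminus E$.

\medskip\noindent{\bf Step 3. The curvature.}
We compute in the coordinate $\zeta$ near a vertex, and in fixed charts elsewhere. We claim that, on $\Omega$ and off the support of $\mu$ and the poles of $\alpha$,
\begin{equation}\label{curv}
\Delta\log U\ge-|\Delta t|-n^{-1}.
\end{equation}
Where $\chi$ is locally $0$ or $1$, this follows from the definition of $U$ or from (\ref{arc}), together with
\begin{equation}\label{convex}
\Delta\log(e^{u_1}+e^{u_2})\ge\frac{e^{u_1}\Delta u_1+e^{u_2}\Delta u_2}{e^{u_1}+e^{u_2}} .
\end{equation}
On the remaining set we choose local holomorphic functions $\phi_1,\phi_2$ with real parts $ng+\Psi_1$ and $-ng+\Psi_2$. With $F_1=Re^{\phi_1}$ and $F_2=Qe^{\phi_2}$,
\[
U=e^{t}|F_1|^2+e^{-t}|F_2+\eta F_1|^2,\qquad\eta=\frac{\chi\,e^{\phi_2-\phi_1}}{\alpha^*-\alpha}.
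\]
On $\Omega$ we have $|x|\le C\log n$ near the vertices. Hence $e^{\pm t}$ and their first two derivatives are at most $n^C$, while $\eta$ and its first two derivatives are at most $n^Ce^{-2ng}$. The curvature of this metric therefore differs from that of ${\rm diag}(e^t,e^{-t})$ by at most $n^Ce^{-2ng}$.

On the set in question, $g\ge c\tau$ near the vertices and $g$ has a positive lower bound elsewhere. So this error is $o(n^{-1})$ once $C_0$ is large enough, and we fix such a $C_0$. The usual lower bound for the Laplacian of the logarithm of the norm of the holomorphic section $(F_1,F_2)$ gives (\ref{curv}).

\medskip\noindent{\bf Step 4. The maximum principle.}
Let $T$ be the monic polynomial whose zeros are the finite poles of $\alpha$ in $D$, with multiplicities. Let $\omega_e$ be a cutoff equal to $1$ near $e$, and put
\[
\beta=\log|T|^2-\frac{2\deg T}{\Gamma}\log\tau-C'\sum_{e\in E}\omega_e\log|x|+C''\sum_{e\in E}\log\frac{1+|z|^2}{|z-e|^2}.
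\]
We have $\Delta(-\log|x|)=x^{-2}$. By Lemma \ref{szego} we can choose $C'$ and then $C''$, depending only on $\alpha$, so that $\Delta\beta\ge|\Delta t|+x^{-2}$ near the vertices and $\Delta\beta\ge|\Delta t|+1$ elsewhere. The function $\beta$ is smooth at $\infty$, and $|\beta|\le C\log n$ on $\Omega$ near the vertices.

Let $u=\log U+\beta$. On $\partial\Omega$ we have $ng\le C\log n$, so (\ref{norm}) gives
\begin{equation}\label{bdry}
\Bigl|\max_{\partial\Omega}u+2\kappa\log n\Bigr|\le C\log n .
\end{equation}
In case (a), and for $k=0$, the function $u$ is bounded above near the points of $\mu$, the poles of $\alpha$ and $\infty$. So it is subharmonic on $\Omega$, and $u\le\max_{\partial\Omega}u$.

In case (b), $u$ is subharmonic outside $B$. If its maximum exceeded $\max_{\partial\Omega}u$, it would be attained at a point of $B$. At that point $U\ge n^{-2\kappa-C}$ by (\ref{bdry}). If $C_1$ is large, the term of $U$ which carries $\mu$ is then less than $U/n$. By (\ref{convex}) we get $\Delta u>0$ there, which is impossible. So $u\le\max_{\partial\Omega}u$ in this case too.

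For $k=0$ this proves 1. In general it shows that
\[
|R|e^{ng},\ |Q|e^{-ng}\le n^C(n\tau)^{-\kappa}
\]
on the part of $\Omega$ where $\gamma x\le-\frac12\log n$. Outside $\Omega$ we have $|P|,|Q|\le1$, $ng\le C\log n$ and $M\ge n^{-1}$. Moreover $|\alpha|\le n^C$ there as long as $\gamma x\ge-2\log n$. This proves (\ref{star}). $\square$

\section{A nonlinear Wronskian}

The goal of this section is the following statement.

\begin{proposition}\label{noconc}
There is $\kappa_0$ such that, for any $\kappa\ge\kappa_0$, only finitely many $n$ satisfy (\ref{star}) at every vertex. $\square$
\end{proposition}

Suppose the contrary. Then there is a sequence along which $\kappa\to\infty$, $n\ge\kappa$ and (\ref{star}) holds. We pass to subsequences freely, and constants may now depend on the sequence. We may assume that the maximum in (\ref{norm}) is attained near one fixed vertex, where we use the notation of Section \ref{coord}. Put
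\[
\ell=\log n,\qquad ne^{\gamma x_1}=\ell,\qquad\D(r)=\{|\zeta-x_1|<r\ell\}.
\]

\begin{definition}
A sequence of functions is {\bf moderate} if it is bounded by $n^{O(1)}$ on every disk $|\zeta-x_1|\le T$ with $T$ fixed. It is {\bf negligible} if on every such disk it is $O(n^{-s})$ for every $s$. $\square$
\end{definition}

By (\ref{star}), the functions $P,Q,R^j$ are moderate. By the three circles theorem, a moderate holomorphic function which is $O(n^{-s})$ for every $s$ on $|\zeta-x_1|\le1$ is negligible. The maximum in (\ref{norm}) is attained at a bounded distance from $x_1$. Therefore {\em $P$ and $Q$ are not both negligible along any subsequence}.

\subsection{Separation of the branches}

Distant branches of a function such as $\log^3z$ may take the same value. The next lemma says that this does not happen among $c\log n$ consecutive ones.

\begin{lemma}\label{sep}
There is $\varepsilon\in(0,1/(20\gamma))$ such that the following holds for large $n$. If $\bar\Sigma_i$ and $\bar\Sigma_j$ meet $\D(6\varepsilon)$, then $|\alpha_j|\le n^C$ on $\D(6\varepsilon)$, and either $\alpha_i\equiv\alpha_j$ or $|\alpha_i-\alpha_j|\ge n^{-C}$ on $\D(6\varepsilon)$. $\square$
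\end{lemma}
{\bf Proof of Lemma \ref{sep}}. We have $\alpha_{j+dq}(\zeta)=\alpha_j(\zeta-2\pi iq)$, so the upper bound follows from (\ref{exp}). For the lower bound it is enough to consider
\[
\alpha_i(\zeta+s)-\alpha_j(\zeta)=\sum_ae^{a\zeta}\bigl(p_{i,a}(\zeta+s)-p_{j,a}(\zeta)\bigr),
\]
where $0\le i,j<dq$, the number $s$ is an integral multiple of $2\pi\sqrt{-1}\,q$, and $|s|,|y|\le C\varepsilon|x|$. When $s$ is bounded there are only finitely many such functions, and the claim follows from their leading terms.

Let $|s|$ be larger than a suitable constant. Take the first $a$ for which $p_{i,a}$ and $p_{j,a}$ are not one and the same constant. If there is none, the difference vanishes identically. If the leading monomials of $p_{i,a}$ and $p_{j,a}$ differ, then $|p_{i,a}(\zeta+s)-p_{j,a}(\zeta)|\ge c$ for small $\varepsilon$. If they agree, their degree $m$ is positive and
\[
|p_{i,a}(\zeta+s)-p_{j,a}(\zeta)|\ge(c|s|-C)\,|\zeta|^{m-1}\ge c .
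\]
In both cases this term dominates the remainder, and $e^{ax}\ge n^{-C}$. $\square$

\medskip
We apply Lemma \ref{motion}, with $r=\varepsilon\ell$, to the distinct functions $\alpha_j$ of Lemma \ref{sep}. Over $\D(\varepsilon)$ the resulting field satisfies
\begin{equation}\label{lip}
|v(\zeta,\xi')-v(\zeta,\xi)|\le C|\xi'-\xi|\Bigl(1+\frac{\bigl|\log|\xi'-\xi|\bigr|+\log^+|\xi|}{\ell}\Bigr).
\end{equation}
To see this, let $\lambda,\tilde\lambda$ be the leaves through $\xi,\xi'$. Choose $i\in\{0,1\}$ with $|\xi-\alpha_i|\ge|\rho_1|/2$ at $\zeta$. The harmonic function $\log|\rho_1|$ is $O(\ell)$ on $\D(6\varepsilon)$, so $\rho_1'/\rho_1=O(1)$. Now apply Lemma \ref{motion}, 2 to $(\lambda-\alpha_i)/(\alpha_{1-i}-\alpha_i)$ and to $(\tilde\lambda-\lambda)/(\alpha_i-\lambda)$, and add the logarithmic derivatives. A quotient which is identically $1$ contributes nothing.

Taking $\xi=\alpha_j$ in (\ref{lip}) and using Gronwall's inequality, we obtain for every leaf $\lambda\ne\alpha_j$
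\begin{equation}\label{harnack}
\sup_{\D(\varepsilon)}\Bigl(\ell+\bigl|\log|\lambda-\alpha_j|\bigr|\Bigr)\le C\inf_{\D(\varepsilon)}\Bigl(\ell+\bigl|\log|\lambda-\alpha_j|\bigr|\Bigr).
\end{equation}

\subsection{Smallness of the Wronskian}

Let $f=P/Q$, and let primes denote derivatives in $\zeta$. We define
\[
W=Q^2\bigl(f'-v(\zeta,f)\bigr).
\]

\begin{lemma}\label{wr}
$W$ is negligible. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{wr}}. Since $\alpha_j$ is a leaf and $f-\alpha_j=-R^j/Q$,
\[
W=R^jQ'-(R^j)'Q-Q^2\bigl(v(\zeta,f)-v(\zeta,\alpha_j)\bigr).
\]
We estimate this on $\bar\Sigma_j\cap\D(\varepsilon)$. On a disk of radius $1/n$, the functions $ng$ and $\log M$ vary by $O(1)$. If such a disk leaves $\bar\Sigma_j$, then $ng=O(1)$ on it, and we use $R^j=R^{j\pm1}+Q(\alpha_j-\alpha_{j\pm1})$. So (\ref{star}) and Cauchy's inequality bound the first two terms by $n^CM$.

Put $a=|R^j|e^{ng}$ and $b=|Q|e^{-ng}$, so that $a,b\le n^CM$. By (\ref{lip}) the last term is at most
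\[
Cab\,(1+2ng+|\log a|+|\log b|)\le n^CM .
\]
Hence $|W|\le n^CM(x)$ on $\D(\varepsilon)$.

Off the discrete set where $Q=0$ or $f$ meets one of the $\alpha_j$, Lemma \ref{motion}, 1 gives
\[
W_{\bar\zeta}=-Q^2v_{\bar\xi}\,\overline{(f'-v)},\qquad\mbox{so}\qquad|W_{\bar\zeta}|\le\frac C\ell\,|W| .
\]
Let $h$ be the Cauchy transform over $\D(\varepsilon)$ of $W_{\bar\zeta}/W$, taken to be $0$ where $W=0$. The radius of the disk is $\varepsilon\ell$, so $|h|\le C$. The function $We^{-h}$ is bounded and holomorphic off a discrete set, hence holomorphic on $\D(\varepsilon)$.

This function is at most $n^C$ everywhere, and at most $n^{C-\kappa\gamma\varepsilon/2}$ where $x\ge x_1+\varepsilon\ell/2$. By the two constants theorem $|W|\le n^{C-c\kappa}$ on $\D(\varepsilon/2)$. As $\kappa\to\infty$, the lemma follows. $\square$

\subsection{Proof of Proposition \ref{noconc}}

We need one more observation.

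\begin{lemma}\label{poisson}
Let $H$ be $P$ or $Q$, and let $s_0,\dots,s_{d-1}\in\{\pm1\}$ satisfy $\sum s_j<0$. Suppose that for one constant $C$ we have
\[
|H|\le n^Ce^{s_jng}+(\mbox{negligible})\qquad\mbox{on }\bar\Sigma_j\cap\D(\varepsilon),\quad0\le j<d .
\]
Then $H$ is negligible. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{poisson}}. Fix $T$. On the circle $x=x_1+T$, for large $n$,
\[
\log|H|\le\bigl(C+1+s_je^{\gamma T}|\sin\gamma y|\bigr)\ell\qquad(y_j\le y\le y_{j+1}).
\]
The function $s_j|\sin\gamma y|$ has negative mean, and $H$ is holomorphic in $w$. For a constant $T_0$ independent of $T$, the Poisson kernel is sufficiently close to $1$ at the points with $x\le x_1+T-T_0$. There $\log|H|\le(C+1-ce^{\gamma T})\ell$. Since $T$ is arbitrary, $H$ is negligible. $\square$

\medskip\noindent{\bf Step 1. $f$ is close to a leaf.}
Suppose that $Q$ is negligible along a subsequence. Then $P=Q\alpha_j-R^j$ is negligible by (\ref{star}) and Lemma \ref{poisson}, which is excluded. Hence $\sup_{|\zeta-x_1|\le1}|Q|\ge n^{-C}$. By Cartan's minimum modulus theorem \cite[Chapter I, \S8]{l}, there is a circle $|\zeta-x_1|=r$ with $1\le r\le2$ on which $|Q|\ge n^{-C}$.

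Let $\lambda$ be the leaf which agrees with $f$ at one point of this circle. At that point $|\lambda|\le n^C$, and one of $|\lambda-\alpha_0|$, $|\lambda-\alpha_1|$ is at least $n^{-C}$. By (\ref{harnack}), $|\lambda|\le n^C$ on $\D(\varepsilon)$.

Fix $s>0$ and put $\delta=|f-\lambda|$. By Lemma \ref{wr} and (\ref{lip}), for large $n$ the derivative of $\delta$ along the circle is at most
\[
n^{-s}+C\delta\bigl(1+|\log\delta|/\ell\bigr).
\]
This is at most $C(2+s)\delta$ whenever $n^{-s}\le\delta\le1$. Hence $\delta=O(n^{-s})$ on the circle. It follows that $P-\lambda Q$ is negligible, that is,
\begin{equation}\label{leaf}
R^j=Q(\alpha_j-\lambda)+(\mbox{negligible}).
\end{equation}

\medskip\noindent{\bf Step 2. Reduction to the alternating case.}
By (\ref{harnack}), after passing to a subsequence, for each $0\le j<d$ either $\alpha_j-\lambda$ is negligible or $|\alpha_j-\lambda|\ge n^{-C}$ on $\D(\varepsilon)$. Let $J\subset\Z$ consist of the indices of the first kind and their translates by $d\Z$.

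By (\ref{leaf}) and the identity $R^{j+d}(\zeta+2\pi i)=R^j(\zeta)$, the function $R^j$ is negligible for every $j\in J$. For $i,j\in J$, the product $Q(\alpha_i-\alpha_j)$ is therefore negligible. By Lemma \ref{sep} this forces $\alpha_i\equiv\alpha_j$. In particular $J$ contains no two consecutive integers.

For $0\le j<d$ with $j\notin J$, (\ref{leaf}) and (\ref{star}) give
\[
|Q|\le n^Ce^{-ng}+(\mbox{negligible})\qquad\mbox{on }\bar\Sigma_j\cap\D(\varepsilon).
\]
For $j\in J$ we have $|Q|\le n^Ce^{ng}$. If $J$ contained fewer than $d/2$ residues modulo $d$, Lemma \ref{poisson} would make $Q$ negligible. So $d$ is even, and $J$ is the set of all even integers or the set of all odd integers.

\medskip\noindent{\bf Step 3. The alternating case.}
The common branch $\alpha_*=\alpha_j$ $(j\in J)$ is $2\pi i$-periodic, hence meromorphic at $w=0$. Put $R_*=Q\alpha_*-P$. Now $\gamma$ is an integer, and we choose $G=\pm iw^\gamma$ so that ${\rm Re}\,G=g$ on $\Sigma_j$ for $j\in J$. Then ${\rm Re}\,G=-g$ on the other strips.

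Let $x_*=-\ell/(2\gamma)$, so that $M(x_*)=n^{-\kappa/2}$. Consider
\[
\sigma=R_*e^{nG}.
\]
By (\ref{star}) and the identity $R_*=R^j+Q(\alpha_*-\alpha_j)$, we have $|\sigma|\le n^{C-\kappa/2}$ on the circle $x=x_*$. The function $\sigma$ has at most a pole of bounded order at $w=0$. So a bound of the same form holds for $x_1-1\le x\le x_*$.

Let $\psi(x)$ be a cutoff which is $0$ for $x\le x_1-1$ and $1$ for $x\ge x_1$. Let $\chi_j(y)$ be the translates of a cutoff, equal to $1$ on $\Sigma_j$ and supported within distance $\pi/(4\gamma)$ of $\Sigma_j$. Then
\[
H=e^{-nG}\Bigl(Q+\psi\sum_{j\notin J}\frac{\chi_jR_*}{\alpha_j-\alpha_*}\Bigr)
\]
is a smooth function of $w$ on the disk $x\le x_*$.

On the boundary circle, $H=e^{-nG}R^j/(\alpha_j-\alpha_*)$ in $\Sigma_j$ for $j\notin J$. In the other strips $|H|\le|Q|e^{-ng}+n^C|\sigma|$. Hence $|H|\le n^{C-\kappa/2}$ on the boundary. Moreover
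\[
H_{\bar\zeta}=\sigma e^{-2nG}\sum_{j\notin J}\frac{(\psi\chi_j)_{\bar\zeta}}{\alpha_j-\alpha_*}.
\]
On the support of this expression, either ${\rm Re}\,G\ge0$ or $n|G|\le\ell$. So $|H_{\bar w}|\le n^{C-\kappa/2}$ on the disk.

Subtracting the Cauchy transform of $H_{\bar w}$ and applying the maximum principle, we get $|H|\le n^{C-\kappa/2}$ on the whole disk. For $x\le x_1-1$ we have $Q=He^{nG}$, so $|Q|\le n^{C-\kappa/2}$ there. By the three circles theorem $Q$ is negligible, contrary to Step 1. This contradiction proves Proposition \ref{noconc}. $\square$

\section{Proof of Theorem \ref{main}}

It remains to put Sections 3 and 4 together. Fix a positive integer $N\ge2\Gamma\kappa_0$.

\medskip\noindent{\bf Proof of Theorem \ref{main}}. Suppose that $Q_n$ or $R_n$ has at least $N$ zeros in a compact $K\subset D$ for infinitely many $n$. Then Proposition \ref{conc}, 2(a) with $k=N$ contradicts Proposition \ref{noconc}. This proves 1.

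For 2, choose a closed disk $B\subset D'$. By Proposition \ref{conc}, 1, the functions $|Q|e^{-ng}$ and $|R|e^{ng}$ are at most $n^{C_1}$ on $D'$ for large $n$. By Proposition \ref{conc}, 2(b) and Proposition \ref{noconc}, each of them exceeds $n^{-C_1N}$ somewhere on $B$.

Let $G_{D'}\ge0$ be the Green function of $D'$. The function
\[
\log|Q|-ng+\sum_iG_{D'}(\cdot,p_i)
\]
is harmonic on $D'$. It is at most $C_1\log n$ on $D'$, and at least $-C_1N\log n$ at a point of $B$. By Harnack's inequality it is $O(\log n)$ on $K$.

We have $G_{D'}(z,p)=-\log|z-p|+O(1)$ uniformly for $z\in K$ and $p\in D'$, and there are at most $N$ points $p_i$. The same argument applies to $R$. Therefore on $K$
\[
|Q|=n^{O(1)}e^{ng}\prod_i|z-p_i|,\qquad|R|=n^{O(1)}e^{-ng}\prod_i|z-r_i| .
\]
Dividing, we obtain 2. $\square$

\medskip\noindent{\bf Proof of Corollary \ref{cor}}. By the theorems of Chudnovsky and Katz (see \cite{d-g-s}), the minimal differential equation of a $G$-function is Fuchsian with rational exponents. So $F(1/z)$ is algebro-logarithmic when $F$ is not rational.

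By Theorem \ref{main}, 1, every subsequence has a subsequence along which the counting measures of the zeros of $Q_n$ converge vaguely on $D$. The limit is supported on at most $N$ points. Away from these points, Theorem \ref{main}, 2 gives $|\alpha-\pi_n|\le n^Ce^{-2ng}$ on each compact set, and this tends to $0$. $\square$

\end{document}
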